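\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Om{\Omega}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\p{\partial}
\def\na{\nabla}
\def\bn{\overline\nabla}
\def\lan{\langle}
\def\ran{\rangle}
\def\n{\mathbf n}
\def\D{\mathcal D}
\def\dd{\mathsf d}
\def\Ric{\overline{\mathrm{Ric}}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}

\begin{document}

\title{The Dirichlet problem for extremal graphs of codimension two in spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for spacelike graphs of codimension two with zero mean curvature, in every dimension, in warped product spacetimes satisfying the null energy condition. The boundary values of the spacelike component are arbitrary. Those of the time component are subject to a null mean convexity condition, but to no smallness condition. The solution is smooth and unique. In Minkowski space the convexity condition is also necessary, so it is a sharp criterion of Jenkins-Serrin type for this system. As an application, every star-shaped spacelike sphere at infinity of the Poincar\'e patch of anti-de Sitter space bounds exactly one extremal submanifold.
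\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For hypersurfaces, the Dirichlet problem for graphs of zero mean curvature has a classical answer. Jenkins-Serrin \cite{JS} proved that the minimal surface equation is solvable for all boundary values exactly when the domain is mean convex. The problem for maximal hypersurfaces was solved by Bartnik-Simon \cite{BS} in Minkowski space, and Bartnik \cite{Ba} treated curved spacetimes.

In higher codimension, the answer depends on the signature of the normal bundle. When it is negative definite, Li \cite{Li} obtained general existence and uniqueness results. When it is positive definite, Lawson-Osserman \cite{LO} showed that existence, uniqueness and regularity can all fail. In that case Ding-Jost-Xin \cite{DJX} solved the problem on mean convex domains when one component of the boundary data is arbitrary and the others are small in terms of it. They also observed that a small linear second component can already destroy solvability, since it changes the metric in which mean convexity has to be measured.

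In codimension two there remains the case of a Lorentzian normal bundle. A spacelike submanifold of codimension two in a spacetime is called \emph{extremal} if its mean curvature vector vanishes. It is a saddle point of area with infinitely many directions of each sign, so it cannot be found by minimizing or maximizing. Such submanifolds enter the formula of Hubeny-Rangamani-Takayanagi \cite{HRT} for entanglement entropy, where their existence is usually assumed. Wall \cite{Wa} gave a maximin construction, which he does not claim to be mathematically complete. Grado-White, Marolf and Weinberg \cite{GMW} studied its version with a boundary at finite distance; they assume piecewise smoothness and single this out as an open issue. The minimizing step on a fixed slice can be made rigorous (see Wood \cite{Wo}). For the full system we know of no published existence theorem for large data, apart from situations where it reduces to a single equation or can be integrated. In this paper we settle the non-parametric problem in all dimensions.

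Let $n\ge2$ and let $N=I\times S$ be a globally hyperbolic spacetime of dimension $n+1$, with metric $h=-a^2dt^2+h_t$ and Cauchy hypersurfaces $\{t\}\times S$. Every globally hyperbolic spacetime has this form \cite{BeS1}. For a smooth function $\rho>0$ on $N$, put
$$M=N\times\R,\qquad \bar g=h+\rho^2dz^2,\qquad Z=\p_z.$$
The \emph{null energy condition} is $\Ric(L,L)\ge0$ for all null vectors $L$ of $M$.

Let $\Om\subset S$ be a relatively compact connected domain with smooth nonempty boundary. Let $\tau$ be a smooth function on $S$ whose graph $S_\tau\subset N$ is a spacelike Cauchy hypersurface. We write $\Om_\tau$ and $\gamma$ for the parts of $S_\tau$ over $\Om$ and $\p\Om$, $T_0$ for the future unit normal of $S_\tau$, and $\n$ for the inner unit normal of $\gamma$ in $S_\tau$. The domain of dependence $\D$ of $\Om_\tau$ is the set of points of $N$ that are not causally related to any point of $S_\tau\setminus\Om_\tau$. Here every point counts as causally related to itself. We call $\Om_\tau$ \emph{null mean convex} if the mean curvature vector of the cylinder $\mathcal C=\gamma\times\R\subset M$ satisfies
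\begin{equation}\label{NMC}
\lan H_{\mathcal C},\n\ran\ge|\lan H_{\mathcal C},T_0\ran|.
\end{equation}
A pair $(f,u)$ of functions, or its graph $\{(f(x),x,u(x))\}\subset M$, is \emph{admissible} if the graph of $f$ is spacelike in $N$, up to the boundary. Given $\varphi\in C^\infty(\overline\Om)$, we look for an admissible graph $\Si$ over $\overline\Om$ with
\begin{equation}\label{DP}
H_\Si=0,\qquad (f,u)=(\tau,\varphi)\quad\text{on }\p\Om.
\end{equation}
Let $\G$ denote the graph of $(\tau,\varphi)$ over $\p\Om$.

\begin{theorem}\label{main}
Suppose that $\overline\D$ is compact, that the null energy condition holds on $\D\times\R$, and that $\Om_\tau$ is null mean convex. Then for every $\varphi\in C^\infty(\overline\Om)$ the problem \eqref{DP} has a unique admissible solution $(f,u)\in C^\infty(\overline\Om,\R^2)$. Moreover, its graph contains every compact immersed extremal submanifold with boundary in $\G$ and interior in $\D\times\R$.
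\end{theorem}

No timelike symmetry is assumed, and \eqref{NMC} does not involve $\varphi$. In Minkowski space this condition cannot be weakened.

\begin{theorem}\label{sharp}
Let $\Om\subset\R^n$ be a smooth bounded domain, and let $\tau\in C^\infty(\R^n)$ with $\sup|D\tau|<1$. Put $g_{ij}=\delta_{ij}-f_if_j+u_iu_j$. The problem
\begin{equation}\label{flat}
g^{ij}f_{ij}=g^{ij}u_{ij}=0\ \text{ and }\ |Df|<1\ \text{ on }\overline\Om,\qquad (f,u)=(\tau,\varphi)\ \text{ on }\p\Om
\end{equation}
has a solution in $C^2(\overline\Om,\R^2)$ for every $\varphi\in C^\infty(\overline\Om)$ if and only if $\Om_\tau$ is null mean convex.
\end{theorem}

For $\tau=0$ this is the criterion of Jenkins-Serrin.

We can also move the boundary to infinity. Write $X=(x^0,x,y)\in\R\times\R^n\times\R$ and $X^2=-(x^0)^2+|x|^2+y^2$. The Poincar\'e patch of anti-de Sitter space is
$$\mathbb A=\{y>0\},\qquad \bar g=y^{-2}\big(-(dx^0)^2+|dx|^2+dy^2\big).$$
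We call $\G\subset\{y=0\}$ \emph{star-shaped} if $\G=\{(k(x),x,0):\ |x|=R(x/|x|)\}$. Here $R>0$ is smooth on $\mathbb S^{n-1}$, and $k$ is positively homogeneous of degree one, and smooth with $|Dk|<1$ away from the origin.

\begin{theorem}\label{AdS}
For every star-shaped $\G$ there is a smooth, complete, properly embedded extremal $n$-ball $\Si\subset\mathbb A$ whose closure in $\R^{n+2}$ is the compact set $\Si\cup\G$. Every nonempty properly immersed extremal submanifold of $\mathbb A$ without boundary, which is bounded in $\R^{n+2}$ and whose limit points on $\{y=0\}$ lie in $\G$, has image $\Si$.
\end{theorem}

Thus the Hubeny-Rangamani-Takayanagi surface of a star-shaped region in $\mathbb A$ exists and is smooth in every dimension. The case $k=0$ is that of star-shaped minimal hypersurfaces in hyperbolic space, due to Hardt-Lin \cite{HL}. When $X^2$ is constant on $\G$, one obtains maximal hypersurfaces of anti-de Sitter space, which were constructed by Bonsante-Schlenker \cite{BoS}. The Killing field $Z$ is essential in all our proofs, and we make no claim about the parametric problem in a general spacetime.

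Our approach has parallels with that of \cite{DJX}. There, mean convexity is spent on the single large component through a logarithmic barrier, and the slope is estimated jointly with a second pointwise quantity. In their non-existence example, mean convexity is measured on the graph of the remaining component, as it is in \eqref{NMC}. The two quantities we estimate are the slopes $F_+,F_-$ of the two null normals. They satisfy a coupled system whose signs allow us to dispense with smallness, and we can use a continuity method in place of the mean curvature flow.

Several other ingredients have precedents. Engelhardt-Fischetti \cite{EF} showed that the Jacobi system is cooperative under the null energy condition. Our comparison lemma rests on the touching of null hypersurfaces, as in Galloway \cite{Ga} and Wall \cite{Wa}. Barriers under conditions like \eqref{NMC} are familiar from Jang's equation (see \cite{Ei}). The global gradient estimate combines the methods of Bartnik \cite{Ba} and Korevaar \cite{Ko}, and the Liouville lemma uses the weak Harnack inequality in the manner of Hildebrandt-Jost-Widman \cite{HJW}.

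Section 3 contains the boundary estimates. Existence is proved in sections 4 and 5, the necessity of \eqref{NMC} in section 6, and uniqueness in section 7.

\section{Preliminaries}

Let $\Si\subset M$ be a spacelike $n$-dimensional submanifold with second fundamental form $A(X,Y)=(\bn_XY)^\perp$ and $H=\tr A$. The \emph{expansion} of a normal vector $L$ is $\theta(L)=-\lan H,L\ran$. So \eqref{NMC} says that $\theta(-\n\pm T_0)\ge0$ on $\mathcal C$. If $\bar g$ is replaced by $w^{-2}\bar g$, then $\theta(L)$ for normal $L$, and $\Ric(L,L)$ for null $L$, are replaced by
\begin{equation}\label{conf}
\theta(L)-n\,\frac{L(w)}w\qquad\text{and}\qquad \Ric(L,L)+n\,\frac{\Hess w(L,L)}w.
\end{equation}
If $\Si$ is extremal and $V$ is a Killing field, then $\operatorname{div}_\Si V^\top=0$. In particular
\begin{equation}\label{zeq}
\operatorname{div}_\Si(\rho^2\na z)=0,
\end{equation}
so solutions of \eqref{DP} satisfy $\min\varphi\le u\le\max\varphi$.

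For an admissible pair $U=(f,u)$ with induced metric $g_{ij}$, the equation $H=0$ reads $\mathcal M(U)=0$, where
\begin{equation}\label{system}
\mathcal M(U)=\big((dt-df)(H),\,(dz-du)(H)\big)=g^{ij}U_{ij}+B(x,U,DU)
\end{equation}
in local coordinates, with $B$ smooth. By Schauder theory, solutions of \eqref{DP} in $C^2(\overline\Om)$ are smooth on $\overline\Om$.

For causally related $p,q\in N$, let $\dd(p,q)$ be the Lorentzian distance from the earlier to the later point in the metric $\rho^{-2}h$. By global hyperbolicity the causal relation is closed, and $\dd$ is continuous and realized by geodesics \cite[Chapter 14]{ON}. Since $\rho^{-2}\bar g$ is a product, $(p,z)$ and $(q,z')$ are causally related in $M$ if and only if
\begin{equation}\label{causal}
p,q\text{ are causally related and }|z-z'|\le\dd(p,q).
\end{equation}

The set $\D$ lies in $I\times\Om$ and contains every causal curve whose endpoints it contains. If $f$ has spacelike graph over $\overline\Om$ and $f=\tau$ on $\p\Om$, then its graph over $\Om$ lies in $\D$. Indeed, along a future causal curve, $t-f$ and $t-\tau$ have positive derivative at their zeros. A future causal curve starting on the graph over $\Om$ therefore has $t>f=\tau$ when it first reaches $I\times\p\Om$, and $t>\tau$ from then on. Past causal curves are treated in the same way.

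Now let $\Si$ be an admissible graph. The vector $Z^\perp$ is nonzero and orthogonal to the timelike normal of $\mathrm{graph}_f\times\R$, hence spacelike. So there are unique future null normals $\xi_\pm$ with
$$\lan\xi_\pm,Z\ran=\pm1.$$
Put $\Lambda=-\lan\xi_+,\xi_-\ran>0$. Every vector $V$ satisfies
\begin{equation}\label{perp}
V^\perp=-\Lambda^{-1}\big(\lan V,\xi_-\ran\xi_++\lan V,\xi_+\ran\xi_-\big).
\end{equation}
We call $\xi_+$ and $-\xi_-$ the \emph{upward} null normals. We call $\Si$ a \emph{strict supersolution} if both have positive expansion.

With $T=a^{-1}\p_t$, define
$$F_\pm=-\lan T,\xi_\pm\ran\ge\rho^{-1},\qquad \nu^2=1+|T^\top|^2=1+a^2|\na t|^2.$$
Since $\nu^2=-|T^\perp|^2$, \eqref{perp} gives
\begin{equation}\label{nu}
|Z^\perp|^2=\frac2\Lambda=\frac{\nu^2}{F_+F_-}.
\end{equation}
Conversely, let $\xi_\pm$ be any future null vectors with $\lan\xi_\pm,Z\ran=\pm1$. Their common orthogonal complement does not contain $Z$, and it projects onto the spacelike hyperplane $(\xi_++\xi_-)^\perp$ of $TN$. So it is the tangent plane of an admissible graph. Hence, over a compact subset of $N$, \emph{an upper bound for $F_+$ and $F_-$ confines the tangent planes to a compact set of admissible planes}, and conversely. Any other future timelike field could replace $T$ in this statement.

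For a local orthonormal tangent frame $e_i$, write
$$\bn_{e_i}\xi_\pm=\sigma^\pm_{ij}e_j+\omega^\pm_i\xi_\pm,\qquad \sigma^\pm_{ij}=-\lan A_{ij},\xi_\pm\ran,$$
and set
$$\mathcal L_\pm=\Delta-2\omega^\pm\cdot\na,\qquad \kappa_\pm=\Lambda^{-1}\big(|\sigma^\pm|^2+\Ric(\xi_\pm,\xi_\pm)\big).$$
The null energy condition gives $\kappa_\pm\ge0$. On an extremal submanifold, the linearization of $H$ in the direction of a normal field $V$ is the Jacobi operator
$$\mathcal JV=\Delta^\perp V+\lan V,A_{ij}\ran A_{ij}+(\overline R(V,e_i)e_i)^\perp.$$
The following identity is proved in the Appendix.

\begin{lemma}\label{identity}
Let $\Si$ be an admissible extremal graph, $V$ a vector field along $\Si$, and $v_\pm=\lan V,\xi_\pm\ran$. Then
$$\mathcal L_\pm v_\pm=\kappa_\pm(v_++v_-)+E_\pm(V),$$
where
$$E_\pm(V)=\lan\Delta V+\overline R(V,e_i)e_i,\xi_\pm\ran+2\sigma^\pm_{ij}\lan\bn_{e_i}V,e_j\ran$$
and $\Delta V$ is the Laplacian of $V$ along $\Si$ for the connection $\bn$. If $V$ is a Killing field, then $E_\pm(V)=0$. If $V$ is normal, then $E_\pm(V)=\lan\mathcal JV,\xi_\pm\ran$.
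\end{lemma}

\begin{lemma}\label{linear}
Let $\Si$ be a smooth admissible extremal graph over $\overline\Om$ along which the null energy condition holds. Then the linearization of $\mathcal M$, with zero boundary values, is an isomorphism from $C^{2,\alpha}$ to $C^\alpha$. Moreover, there are strict supersolutions $\Si_\delta$ over $\overline\Om$ with $\p\Si_\delta=\p\Si$ that converge smoothly to $\Si$ as $\delta\downarrow0$.
\end{lemma}
\begin{proof}
The principal part is scalar, so the index is zero. Let $V$ be a normal field with $\mathcal JV=0$ and $V=0$ on $\p\Si$. The functions $y_\pm=\pm v_\pm$ satisfy $\mathcal L_\pm y_\pm=\kappa_\pm(y_\pm-y_\mp)$. Suppose that $m=\max_\Si\max\{y_+,y_-\}$ is positive and is attained by $y_+$, say. Then
$$(\mathcal L_+-\kappa_+)(y_+-m)=\kappa_+(m-y_-)\ge0.$$
The strong maximum principle gives $y_+\equiv m$, which contradicts the boundary condition. Hence $y_\pm\le0$. The same holds for $-V$, so $V=0$.

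Now solve $\mathcal JV=-Z^\perp$ with zero boundary values, and write $V=(\dot f\p_t+\dot uZ)^\perp$. The graph $\Si_\delta$ of $(f+\delta\dot f,u+\delta\dot u)$ has upward expansions $\delta+O(\delta^2)$.
\end{proof}

{\bf Notational conventions:} Repeated indices are summed. The operators $\na$ and $\Delta$ are those of $\Si$. Functions on $S$ are also regarded as functions on $N$, $M$ and $S_\tau$. For $P,Q\in M$ we write $p,q$ for their projections to $N$, and $P+c$ for the translate of $P$ by $c$ in the variable $z$. In the estimates, $J\subset I$ is a compact interval containing $\tau(\overline\Om)$ and $f(\overline\Om)$. Positive constants $c_0,C,C_1,\dots$ depend only on $\bar g,\Om,\tau,\varphi,J$, and are uniform when these data vary in a smooth compact family.

\section{Boundary gradient estimates for extremal graphs}

For $P,Q\in M$ with $p,q$ causally related, put
$$e(P,Q)=z(Q)-z(P)+\dd(p,q),$$
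and put $e(P,Q)=-\infty$ otherwise. By \eqref{causal}, $e(P,Q)$ is the largest $c$ such that $P+c$ is causally related to $Q$. The function $e$ is upper semicontinuous, and depends only on the conformal class of $\bar g$. It will play the role of the difference of two solutions of a scalar equation.

\begin{lemma}\label{comparison}
Let $\Si^+$ be a smooth strict supersolution and $\Si$ an immersed extremal submanifold. Let $P\in\Si^+$ and $Q\in\Si$ be interior points, and suppose that the null energy condition holds over every causal curve between $p$ and $q$. Then $e$ does not attain a finite maximum over $\Si^+\times\Si$ at $(P,Q)$.
\end{lemma}
\begin{proof}
Suppose that it does. After translating $\Si^+$, the maximum is $0$. Then $P,Q$ are causally related, while
\begin{equation}\label{sep}
\text{no point of $\Si$ is causally related to a point of $\Si^++c$ with $c>0$.}
\end{equation}

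A null hypersurface transverse to $Z$ is locally a graph $z=\Psi$ over $N$. Its generator $L$ with $\lan L,Z\ran=1$ is $\bn(z-\Psi)$. The expansion of $L$ is the trace of $\Hess(z-\Psi)$ over any spacelike $n$-plane orthogonal to $L$.

Assume first that $P=Q$. Let $z=\Psi$ be the null hypersurface near $P$ generated by the geodesics through $\Si^+$ tangent to $\xi_+$. Every nearby point with $z-\Psi=c$ is causally related to a point of $\Si^++c$. By \eqref{sep}, the restriction of $z-\Psi$ to $\Si$ has a local maximum at $Q$. So $T_Q\Si$ is orthogonal to $\xi_+$, and
$$0\ge\Delta(z-\Psi)=\tr_{T_Q\Si}\Hess(z-\Psi)=\theta(\xi_+)>0,$$
which is absurd.

Now assume that $P\ne Q$. By \eqref{sep} and the openness of the chronological relation, no timelike curve joins $\Si$ to $\Si^+$. We use \cite[Theorem 10.51]{ON}: a causal curve from a spacelike submanifold to a point can be deformed to a timelike one, unless it is a normal null geodesic with no focal point before its end. Applying this from both ends, we find a null geodesic $\beta$ from $Q$ to $P$ that is normal to both submanifolds and has no focal point of either in its interior. The constant $\lan\beta',Z\ran$ is nonzero because $\Si^+$ is admissible. It is positive because $z(P)-z(Q)=\dd(p,q)\ge0$. We normalize it to be $1$, so that $\beta'$ is an upward null normal at $P$.

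The normal null geodesics close to $\beta$ generate two null hypersurfaces, one from $\Si$ and one from $\Si^+$. They are smooth along the interior of $\beta$, and we denote their expansions by $\theta$ and $\theta^+$. Near an interior point $Y$ of $\beta$ they are graphs $z=\Psi$ and $z=\Psi^+$. If $\Psi=\Psi^++c$ somewhere with $c>0$, then a broken causal geodesic joins $\Si$ to $\Si^++c$, contrary to \eqref{sep}. So $\Psi\le\Psi^+$, with equality at $Y$, and therefore $\theta(Y)\ge\theta^+(Y)$. On the other hand, both expansions are nonincreasing along $\beta$ by the Raychaudhuri equation and the null energy condition. Hence
$$\theta(Y)\le\theta(Q)=0<\theta^+(P)\le\theta^+(Y),$$
a contradiction.
\end{proof}

Let $(f,u)$ solve \eqref{DP}. At a point of $\gamma$, the tangent space of the graph of $f$ is spanned by $T\gamma$ and an inward vector
\begin{equation}\label{b}
\n+bT_0,\qquad |b|<1.
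\end{equation}
We have to bound $du$ and keep $|b|$ away from $1$. A single pair of barriers does both. Fix $m>\operatorname{osc}_{\overline\Om}\varphi+\max\dd$, the maximum being taken over causally related pairs in $J\times\overline\Om$.

\begin{lemma}\label{barrier}
Assume the null energy condition on $\D\times\R$. Let $\psi$ be a smooth function on a closed collar of $\p\Om$ in $\overline\Om$, with $\psi=0$ on $\p\Om$ and $\psi\ge m$ on the inner boundary of the collar. Suppose that the graphs of $(\tau,\varphi+\psi)$ and $(\tau,-\varphi+\psi)$ are strict supersolutions. Then every admissible solution of \eqref{DP} with $f(\overline\Om)\subset J$ satisfies
\begin{equation}\label{bdry}
|d(u-\varphi)|\le|d\psi|,\qquad \frac{|b|}{\sqrt{1-b^2}}\le\rho\,\n(\psi)\qquad\text{on }\p\Om.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Si^+$ be the graph of $(\tau,\varphi+\psi)$, and let $(P,Q)$ maximize $e$ over $\Si^+\times\Si$. Both $p$ and $q$ lie in $\D\cup\gamma$. By Lemma \ref{comparison}, $P$ or $Q$ is a boundary point. If $P$ lies over the inner boundary of the collar, then $e(P,Q)<0$ by the choice of $m$. If $p$ or $q$ lies in $\gamma$, then $p=q$ by the definition of $\D$ and the acausality of $S_\tau$, and so $e(P,Q)=0$. Hence $e\le0$. Repeating the argument after the reflection $z\mapsto-z$, we get
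\begin{equation}\label{twosided}
|z(Q)-\varphi(p)|+\dd(p,q)\le\psi(p)
\end{equation}
for all $Q\in\Si$ and all $p\in S_\tau$ over the collar that are causally related to $q$.

Taking $p$ and $q$ over the same point of $\Om$ gives $|u-\varphi|\le\psi$. This proves the first inequality in \eqref{bdry}, and also the second one where $b=0$. At a point of $\gamma$ where $b\ne0$, take curves $q(s)$ in the graph of $f$ and $p(s)$ in $S_\tau$ with initial velocities $\n+bT_0$ and $(1-b^2)\n$. The difference $b^2\n+bT_0$ is timelike, of length $|b|\sqrt{1-b^2}$. So \eqref{twosided} gives
$$s\rho^{-1}|b|\sqrt{1-b^2}\le s(1-b^2)\,\n(\psi)+o(s)\qquad\text{as }s\downarrow0,$$
which is the second inequality.
\end{proof}

\begin{proposition}\label{BGE}
Assume the null energy condition on $\D\times\R$ and \eqref{NMC}. Then every admissible solution of \eqref{DP} with $f(\overline\Om)\subset J$ satisfies $F_\pm\le C$ on $\p\Si$.
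\end{proposition}
\begin{proof}
We work in the Riemannian hypersurface $W=S_\tau\times\R$, with connection $\na^W$ and second fundamental form $A_W=\lan\bn T_0,\cdot\ran$. Let $r$ be the distance to $\gamma$ in $\overline{\Om_\tau}$, and let $\psi=\psi(r)$ with $\psi''\le0$ and $\psi'$ large. The graph of $(\tau,\varphi+\psi)$ is the zero set in $W$ of $\Phi=z-\varphi-\psi(r)$. With $\mathbf N=\na^W\Phi/|\na^W\Phi|$, its upward null normals are positive multiples of $\mathbf N\pm T_0$, and
$$\theta(\mathbf N\pm T_0)=\frac{\tr_{\mathbf N^\perp}\big(\Hess_W(z-\varphi)-\psi'\Hess_Wr-\psi''dr^2\big)}{|\na^W\Phi|}\pm\tr_{\mathbf N^\perp}A_W.$$
Here $|\na^W\Phi|=\psi'+O(1)$ and $\mathbf N=-\na^Wr+O(1/\psi')$. Since $Z$ is orthogonal to $\na^Wr$,
$$\tr_{\mathbf N^\perp}dr^2=1-\lan\mathbf N,\na^Wr\ran^2\ge\rho^{-2}\lan\mathbf N,Z\ran^2=\rho^{-2}|\na^W\Phi|^{-2}.$$
At $r=0$, the trace of $-\Hess_Wr\pm A_W$ over $(\na^Wr)^\perp$ is the expansion $\theta(-\n\pm T_0)$ of $\mathcal C$, which is nonnegative. Consequently, for $r$ small and $\psi'$ large,
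$$\theta(\mathbf N\pm T_0)\ge-Cr-\frac C{\psi'}-c_0\frac{\psi''}{(\psi')^3}.$$
Choose $\lambda>\max\{1,2C/c_0\}$ and
$$\psi(r)=\frac1\lambda\log\Big(1+(e^{\lambda m}-1)\frac r\delta\Big),\qquad0\le r\le\delta.$$
Then $\psi(\delta)=m$, $\psi''=-\lambda(\psi')^2$, $r\psi'\le1$ and $\psi'\ge(1-e^{-\lambda m})/(\lambda\delta)$. For small $\delta$, both expansions are at least $(c_0\lambda-2C)/\psi'>0$. The same computation applies to $-\varphi$, and Lemma \ref{barrier} completes the proof.
\end{proof}

\section{The Dirichlet problem on null mean convex domains}

We first estimate the two slopes together.

\begin{proposition}\label{GGE}
Assume the null energy condition on $\D\times\R$. Then every admissible solution of \eqref{DP} with $f(\overline\Om)\subset J$ satisfies
$$\max_\Si F_\pm\le C\Big(1+\max_{\p\Si}(F_++F_-)\Big).$$
\end{proposition}
\begin{proof}
Let $\phi=e^{K_1(t-\min J)}+K_2z$, with $K_1,K_2\ge1$ to be fixed. Since $t$ and $z$ are bounded, it suffices to bound $F_\pm$ at an interior maximum point of $\log\max\{F_+,F_-\}+\phi$. Assume that $F_+\ge F_-$ at this point; the other case is identical. Write $F,\xi,\sigma,\omega$ for the quantities with index $+$, and put
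$$G=|\na\log F|,\qquad \varsigma=\nu|\sigma|/F.$$

In the Riemannian metric $\bar g+2\lan T,\cdot\ran^2$, unit tangent vectors of $\Si$ have length at most $\sqrt2\nu$, and $\xi$ has length $\sqrt2F$. As $H=0$, we have $\Delta T=\bn^2_{e_i,e_i}T$. Therefore
$$|E_+(T)|\le C\nu^2(F+|\sigma|)=CF(\nu^2+\nu\varsigma).$$
Differentiating $F=-\lan T,\xi\ran$ gives $e_i(F)=-\lan\bn_{e_i}T,\xi\ran-\sigma(e_i,T^\top)+\omega_iF$. Since $\sigma$ is trace-free, its operator norm is at most $\varkappa|\sigma|$ with $\varkappa=\sqrt{1-1/n}$. Hence
$$|\omega-\na\log F|\le\varkappa\varsigma+C\nu.$$
From $F\ge F_-$ and \eqref{nu} we get
$$\frac{\kappa_+(F+F_-)}F\ge\frac{2F_-|\sigma|^2}{\Lambda F}=\varsigma^2.$$
Lemma \ref{identity} with $V=-T$, together with $\varkappa<1$, now yields
\begin{equation}\label{logF}
\Delta\log F\ge G^2-2\varkappa G\varsigma+\varsigma^2-C\nu(G+\varsigma+\nu)\ge c_0G^2-C_1\nu^2.
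\end{equation}

Put $\mu=K_1e^{K_1(t-\min J)}\ge1$, so that $\na\phi=\mu\na t+K_2\na z$. We have $|\Delta t|\le C\nu^2$, and $|\Delta z|\le C\nu|\na z|$ by \eqref{zeq}. Moreover,
\begin{equation}\label{gradz}
K_2|\na z|\le|\na\phi|+C\mu\nu.
\end{equation}
Thus $\Delta\phi\ge K_1\mu|\na t|^2-C\mu\nu^2-C\nu|\na\phi|$. At the maximum point $G=|\na\phi|$, so \eqref{logF} gives
$$0\ge\frac{c_0}2|\na\phi|^2+\mu\Big(K_1\frac{\nu^2-1}{a^2}-C_2\nu^2\Big),$$
with $C_2$ independent of $K_1$ and $K_2$.

Fix $K_1>2C_2\max a^2$. Then $\nu^2\le2$, and $|\na\phi|$ is bounded independently of $K_2$. By \eqref{gradz} we can fix $K_2$ so large that $\rho^2|\na z|^2\le1/2$ at the maximum point. There $|Z^\perp|^2=\rho^2-\rho^4|\na z|^2\ge\rho^2/2$, and \eqref{nu} gives $F_+F_-\le4\rho^{-2}$. Since $F_\pm\ge\rho^{-1}$, we conclude that $F_\pm\le4/\rho$ at that point.
\end{proof}

For a system, a gradient bound does not by itself give higher estimates. We obtain them from a Liouville property.

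\begin{lemma}\label{Liouville}
Let $(f,u)$ be a smooth admissible solution of the equations in \eqref{flat} with $F_\pm$ bounded. Suppose that its domain is $\R^n$, or that it is a closed half-space and the boundary values are affine. Then $(f,u)$ is affine.
\end{lemma}
\begin{proof}
The pair $(f,u)$ is Lipschitz, and $g_{ij}$ is uniformly equivalent to $\delta_{ij}$.

Suppose that the domain is $\{x_n\ge0\}$. Subtracting an affine function from $f$ or $u$, we get a Lipschitz solution $w$ of $g^{ij}w_{ij}=0$ with zero boundary values. Krylov's boundary estimate \cite[Theorem 9.31]{GT} gives
$$\operatorname{osc}_{B_r^+}(w/x_n)\le C(r/R)^\alpha\operatorname{osc}_{B_R^+}(w/x_n)\qquad\text{for }r<R.$$
Letting $R\to\infty$, we see that $w/x_n$ is constant.

Suppose that the domain is $\R^n$, and write $\xi,\sigma,\omega$ for the quantities with index $+$. Differentiating $\lan\xi,Z\ran=1$ gives $|\omega|\le|\sigma|$. Let $V$ be a constant future timelike vector. The functions $-\lan V,\xi_\pm\ran$ and $\Lambda$ lie between positive constants. So by Lemma \ref{identity}, $v=-\lan V,\xi\ran$ satisfies
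$$\Delta v\ge-2|\sigma||\na v|+\epsilon|\sigma|^2\ge-\epsilon^{-1}|\na v|^2$$
for some $\epsilon>0$. Hence $w=\sup e^{v/\epsilon}-e^{v/\epsilon}$ is superharmonic with infimum $0$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, its average over $B_{2R}$ is at most $C\inf_{B_R}w$. So the average of $\sup v-v$ over $B_R$ tends to $0$ as $R\to\infty$.

Apply this to a basis consisting of future timelike vectors. We obtain a vector $\xi_\infty$ such that the averages of the Euclidean norm of $\xi-\xi_\infty$ tend to $0$. Then $\xi_\infty$ is future null with $\lan\xi_\infty,Z\ran=1$, and $\sup v=-\lan V,\xi_\infty\ran$ for every $V$. Letting $V\to\xi_\infty$ in $v\le\sup v$, we get $-\lan\xi_\infty,\xi\ran\le0$. For two future null vectors this forces proportionality, so $\xi\equiv\xi_\infty$. In the same way $\xi_-$ is constant, and the graph is a plane.
\end{proof}

\begin{lemma}\label{higher}
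Let $\mathcal B$ be a unit coordinate ball compactly contained in $\Om$, or a unit coordinate half-ball with flat part in $\p\Om$. Let $U=(f,u)$ be an admissible solution of $\mathcal M(U)=0$ on $\overline{\mathcal B}$, equal to $(\tau,\varphi)$ on the flat part, with $f\in J$ and $F_\pm\le F_0$. Then every derivative of $U$ is bounded on $\mathcal B\cap\{|x|\le1/2\}$ in terms of $F_0$, the chart and the data.
\end{lemma}
\begin{proof}
By Schauder theory it suffices to bound $(1-|x|)|D^2U|$. Suppose that the maxima of this function tend to infinity along a sequence $U_j$, and are attained at $x_j$. Put $\lambda_j=|D^2U_j(x_j)|$ and
$$\widetilde U_j(x)=\lambda_j\big(U_j(x_j+x/\lambda_j)-U_j(x_j)\big).$$
The gradients of $\widetilde U_j$ lie in a fixed compact admissible set. Also $|D^2\widetilde U_j(0)|=1$, and $|D^2\widetilde U_j|\le2$ on the part of the domain in a ball whose radius tends to infinity. The rescaled system \eqref{system} has uniformly Lipschitz coefficients, and its lower order term carries the factor $\lambda_j^{-1}$. If the flat boundary stays at bounded distance, the boundary values subconverge smoothly to affine ones.

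By the Schauder estimates, a subsequence converges locally in $C^2$, up to the boundary, on $\R^n$ or on a half-space. The limit is extremal for a constant metric, which is the Minkowski metric after a linear change of $x$ and a scaling of $t$ and $z$. It is not affine, which contradicts Lemma \ref{Liouville}.
\end{proof}

\begin{proposition}\label{continuity}
Let $(w_s^{-2}\bar g,\tau_s,\varphi_s)$, $0\le s\le1$, be a smooth family of data, where the $w_s$ are positive functions on $N$. Suppose that each member satisfies \eqref{NMC} and the null energy condition over its domain of dependence. Suppose also that the components $f$ of all admissible solutions take values in one compact interval of $I$. If \eqref{DP} is solvable for one $s$, then it is solvable for all $s$.
\end{proposition}
\begin{proof}
The set of $s$ for which there is a solution is open, by Lemma \ref{linear} and the implicit function theorem. By Propositions \ref{BGE} and \ref{GGE} and Lemma \ref{higher}, the solutions are bounded in every $C^k(\overline\Om)$, and their tangent planes stay in a compact set of admissible planes. So the set is also closed.
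\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main}]
We change the metric conformally so that $\Om_\tau\times\{0\}$ becomes extremal. By \cite{BeS2}, every spacelike Cauchy hypersurface is the zero set of a smooth function with past timelike gradient. Let $\hat t$ be such a function for $S_\tau$.

The mean curvature vector of $\Om_\tau\times\{0\}$ is orthogonal to $Z$, by the symmetry $z\mapsto-z$. Let $\vartheta$ be its expansion in the direction $T_0$. Choose $\chi\in C_c^\infty(S)$ with $\chi\ge0$, and with $\chi=1$ and $\n(\chi)\ge|\vartheta|$ on $\gamma$. Since $T_0(\hat t)>0$, we can choose $\zeta\in C_c^\infty(S)$ with
$$n\big(T_0(\chi)+\zeta\,T_0(\hat t)\big)=(1+\chi)\vartheta\qquad\text{on }\overline{\Om_\tau}.$$
Put $w=\cosh(K\hat t)+\zeta\hat t+\chi$, which is positive on $N$ for large $K$. It has the following properties.
\begin{itemize}
\item On $\Om_\tau$ we have $nT_0(w)=w\vartheta$.
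\item On $\gamma$ we have $|T_0(w)|=2|\vartheta|/n\le\n(w)$.
\item If $L$ is null at a point of $\overline\D\times\R$ and $L(\hat t)=1$, then $\Hess w(L,L)\ge(K^2-CK)\cosh(K\hat t)-C$. This is positive for large $K$.
\end{itemize}
Let $w_s=1-s+sw$, $\tau_s=\tau$ and $\varphi_s=(1-s)\varphi$. By \eqref{conf}, the last two properties give \eqref{NMC} and the null energy condition for every $s$. The first shows that $(\tau,0)$ is a solution for $s=1$. The graph of $f$ always lies in $\overline\D$, which is compact and independent of $s$. Proposition \ref{continuity} gives a solution for $s=0$.
\end{proof}

In Minkowski space $\overline\D$ is always compact. So we have also proved that \eqref{NMC} is sufficient in Theorem \ref{sharp}.

\section{The Dirichlet problem at infinity in anti-de Sitter space}

We use the dilations as the Killing flow. On $\{X^2>0\}$ introduce the coordinates
$$X=\frac{e^z}{\cos t}(\sin t,\eta),\qquad t\in I=\Big(-\frac\pi2,\frac\pi2\Big),\quad\eta\in\mathbb S^n,\quad z\in\R.$$
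With $\varrho=\eta_{n+1}$, the metric of $\mathbb A$ on $\{\varrho>0\}$ becomes
$$\bar g=\varrho^{-2}\bar g_0,\qquad\bar g_0=-dt^2+d\eta^2+\cos^2t\,dz^2.$$
It is Einstein, so the null energy condition holds. We take $S=\mathbb S^n$ and $\Om^\epsilon=\{\varrho>\epsilon\}$. When working over a compact subset of $\{\varrho>0\}$, we replace $\varrho^{-2}$ away from that set by a smooth positive function on $S$.

A star-shaped $\G$ is the graph of a pair $(\tau,\varphi)$ over the equator $\{\varrho=0\}$, with $\sin\tau=k$. Since $|Dk|^2=\sin^2\tau+\cos^2\tau\,|d\tau|^2$, we have $|d\tau|<1$. Extend $\tau$ and $\varphi$ smoothly to $\mathbb S^n$, keeping $\tau\in I$ and $|d\tau|<1$.

For $P\in\{y=0\}$, the field $X-P$ is a Killing field of $\mathbb A$, and so are the translations in $x^0,\dots,x^n$. Hence on any extremal submanifold
\begin{equation}\label{AdSmax}
\operatorname{div}_\Si(y^{-2}\na v)=0\qquad\text{for }v=x^0,\dots,x^n\text{ and }v=(X-P)^2.
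\end{equation}

\begin{proof}[Proof of existence in Theorem \ref{AdS}]
Consider the data $(s\tau,s\varphi)$ on $\Om^\epsilon$, for $0\le s\le1$. For $s=0$, the pair $(0,0)$ is a solution. By \eqref{zeq} and \eqref{AdSmax}, $z$ and $x^0=e^z\tan t$ are bounded on any solution. So $f$ lies in a compact interval $J\subset I$ independent of $s$ and $\epsilon$.

Let $L=-\n\pm T_0$ be the null normals of the level sets of $\varrho$ in $S_{s\tau}\times\R$, formed with $\bar g_0$. On $\{0\le\varrho\le1/2\}$, the $\bar g_0$-gradient of $\varrho$ is a spacelike normal of these level sets with positive $\n$-component. So $-L(\varrho)\ge c_0$ there, and \eqref{conf} gives
\begin{equation}\label{AdSexp}
\theta(L)\ge nc_0/\varrho-C
\end{equation}
in the metric $\bar g$. Thus \eqref{NMC} holds for small $\epsilon$. Proposition \ref{continuity} gives a solution $\Si^\epsilon$ over $\Om^\epsilon$ with data $(\tau,\varphi)$.

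To obtain estimates independent of $\epsilon$, take $\psi=\lambda(\varrho-\epsilon)$ on $\{\epsilon\le\varrho\le\delta\}$, with $\epsilon\le\delta/2$. The graphs of $(\tau,\pm\varphi+\psi)$ are level sets of $\varrho-(z\mp\varphi)/\lambda$ in $S_\tau\times\R$. As $\lambda\to\infty$, their upward null directions and their mean curvature vectors for $\bar g_0$ tend uniformly to those of the level sets of $\varrho$. So for large $\lambda$ they satisfy \eqref{AdSexp}, with other constants independent of $\epsilon$, $\delta$ and $\lambda$. Fix $\delta$ so small that they are strict supersolutions, and then fix a large $\lambda\ge2m/\delta$.

Both $m$ and $\rho\,\n$ depend only on the conformal class. So Lemma \ref{barrier} confines the tangent planes of $\Si^\epsilon$ along $\p\Si^\epsilon$ to a compact set of admissible planes of $\bar g_0$, independent of $\epsilon$.

The positive functions
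$$\widehat F_\pm=-\lan\p_{x^0},\xi_\pm\ran=-\frac{\lan\p_{x^0},\xi_\pm\ran}{|\lan Z,\xi_\pm\ran|}$$
take the same values for $\bar g$ and $\bar g_0$. Since $\p_{x^0}$ is a Killing field of $\bar g$, Lemma \ref{identity} gives $\mathcal L_\pm\widehat F_\pm\ge0$. By the maximum principle, all tangent planes of $\Si^\epsilon$ lie in a fixed compact set of admissible planes of $\bar g_0$.

By Lemma \ref{higher}, a subsequence converges smoothly on compact subsets of the open hemisphere as $\epsilon\to0$. The limit $(f,u)$ is Lipschitz on the closed hemisphere, equals $(\tau,\varphi)$ on the equator, and has $\sup|df|<1$. Its graph $\Si$ is extremal. It is complete, because its metric dominates a positive multiple of the hyperbolic metric $\varrho^{-2}d\eta^2$.
\end{proof}

\section{Non-existence results}

As in \cite{JS,DJX}, we combine a local and a global barrier, both of infinite slope. Here they must work for every position of the unknown hypersurface $t=f$.

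\begin{proof}[Proof of necessity in Theorem \ref{sharp}]
Suppose that \eqref{NMC} fails at a point of $\gamma$. After a translation, and a time reflection if necessary, this point is the origin of $N$ and
$$\theta_0=-\lan H_{\mathcal C},L_0\ran>0,\qquad\text{where }L_0=\n+T_0\text{ at the origin}.$$
For $p=(t,x)$ put $\|p\|=|t|+|x|$. Let $\Si$ be the graph of a solution of \eqref{flat}. In this proof the constants do not depend on $\varphi$ or on $\Si$. On $\Si$ we have $\Delta z=0$, and $|\na z|\le1$ because $Z^\perp$ is spacelike.

We begin with an observation. Let $s$ be a smooth function, and let $z+\lambda\sqrt s$ have a local maximum $m$ on $\Si\cap\{s\ge0\}$ at $Q$. Then $\lambda^2s-(m-z)^2\le0$ on $\Si$ near $Q$, with equality at $Q$. If $Q$ is an interior point of $\Si$, it follows that
\begin{equation}\label{touch}
|\na s|\le2\sqrt s/\lambda,\qquad\Delta s\le2/\lambda^2\qquad\text{at }Q.
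\end{equation}
If $Q\in\p\Si$ and $s(Q)=0$, then the inward derivatives of $s$ at $Q$ are nonpositive.

\emph{Step 1.} Let $r$ be the signed distance to $\gamma$ in $S_\tau$, positive in $\Om_\tau$. The method of characteristics gives a smooth function $\Psi$ near the origin of $N$ with null gradient, such that $\Psi=r$ and $\bn\Psi=\na^{S_\tau}r+T_0$ on $S_\tau$. Regard it as a function on $M$. At the origin $\Hess\Psi(L_0,\cdot)=0$. So the trace of $\Hess\Psi$ over every spacelike $n$-plane orthogonal to $L_0$ equals its trace over $T\mathcal C$, which is $\theta_0$. Put
$$s=\Psi+(t-\tau)^2.$$
We claim that there is $\epsilon>0$ such that every spacelike $n$-plane $\Pi$ at a point with $\|p\|\le\epsilon$ satisfies
\begin{equation}\label{claim}
\big|ds|_\Pi\big|\le\epsilon\quad\Longrightarrow\quad\tr_\Pi\Hess s\ge\epsilon.
\end{equation}

Otherwise there are counterexamples $\Pi_j$ with $\epsilon=1/j$. Choose orthonormal bases of $\Pi_j$ in which $e_2,\dots,e_n$ are orthogonal to $\p_t$, and hence bounded. If $e_1$ is bounded along a subsequence, the planes subconverge to a spacelike plane orthogonal to $L_0$. The trace of $\Hess s$ over it is at least $\theta_0$, a contradiction. If $e_1$ is unbounded, then after division by its Euclidean length it subconverges to a nonzero null vector orthogonal to $L_0$, that is, to a multiple of $L_0$. As $\Hess s(L_0,L_0)=2\big(L_0(t-\tau)\big)^2>0$, the traces tend to $+\infty$. This is again a contradiction, and \eqref{claim} is proved.

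Fix $\lambda$ so large that \eqref{touch} is incompatible with \eqref{claim} on $\{\|p\|\le\epsilon,\ s\ge0\}$. On $\gamma$ we have $s=0$ and $ds(\n+bT_0)=1-b>0$, with $b$ as in \eqref{b}. By the observation, the maximum of $z+\lambda\sqrt s$ over $\Si\cap\{\|p\|\le\epsilon,\ s\ge0\}$ can only be attained where $\|p\|=\epsilon$. Thus
\begin{equation}\label{step1}
\varphi(0)\le\max_{\Si\cap\{\|p\|=\epsilon\}}z+C.
\end{equation}

\emph{Step 2.} Assume that $\varphi=0$ on $\gamma\cap\{\|p\|\ge\epsilon\}$, and put $s_\pm=|x|^2-(t\mp\epsilon)^2$. The graph of $f$ lies in $\D\cup\gamma$, so $|t|\le|x|$ on $\Si$. It follows that a point of $\Si$ has $\|p\|\ge\epsilon$ exactly when $s_+\ge0$ or $s_-\ge0$. Moreover,
$$\Delta s_\pm=2n-2|\na z|^2\ge2.$$
By \eqref{touch} with $\lambda=2$, the maximum of $z+2\sqrt{s_\pm}$ over $\Si\cap\{s_\pm\ge0\}$ is attained at a point of $\p\Si$, and $z=0$ at such a point. Hence $z\le C$ on $\Si\cap\{\|p\|\ge\epsilon\}$.

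Together with \eqref{step1}, this gives $\varphi(0)\le C_1$. So \eqref{flat} has no solution if $\varphi$ vanishes on $\gamma\cap\{\|p\|\ge\epsilon\}$ and $\varphi(0)>C_1$.
\end{proof}

\section{Uniqueness of solutions}

\begin{proof}[Proof of uniqueness in Theorem \ref{main}]
Let $\Si$ be the graph of a solution $(f,u)$, and let $\Si'$ be a compact immersed extremal submanifold with boundary in $\G$ and interior in $\D\times\R$. By section 2, this includes every other admissible solution.

Let $\Si_\delta$ be given by Lemma \ref{linear}, and let $(P,Q)$ maximize $e$ over $\Si_\delta\times\Si'$. By Lemma \ref{comparison}, $p$ or $q$ lies in $\gamma$. Then $p=q$ and $P=Q\in\G$, so the maximum is $0$. Now take any point $(t,x,z)\in\Si'$, compare it with the point of $\Si_\delta$ over $x$, and let $\delta\to0$. Doing the same after the reflection $z\mapsto-z$, we obtain
\begin{equation}\label{unique}
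|z-u(x)|+\dd\big((f(x),x),(t,x)\big)\le0.
\end{equation}
Since the $t$-lines are timelike, $t=f(x)$ and $z=u(x)$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{AdS}]
Let $\Si$ be the graph constructed in section 5, and let $\Si'$ be as in the statement. By \eqref{AdSmax}, $\Si'$ has no compact component, and each function listed there lies on $\Si'$ between its minimum and its maximum over $\G$. In particular $X^2$ is bounded below by a positive constant, so $\overline{\Si'}$ is a compact subset of $M=I\times\mathbb S^n\times\R$.

For $c\ne0$, the sets $\G$ and $e^c\G$ are disjoint subsets of the acausal cone $\{x^0=k(x),\ y=0\}$. So for $P\in e^c\G$ the function $(X-P)^2$ is positive on $\G$, and hence on $\overline\Si$ and $\overline{\Si'}$. Translation by $c$ in $z$ is dilation by $e^c$. Therefore $e(P,Q)\le0$ for every pair $(P,Q)\in\overline\Si\times\overline{\Si'}$ with $P\in\G$ or $Q\in\G$.

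Fix $c>0$. The pairs in $\overline\Si\times\overline{\Si'}$ with $e\ge c$ form a compact set, so for all small $\epsilon$ both points of any such pair lie over $\Om^\epsilon$. Apply Lemma \ref{linear} to the part of $\Si$ over $\overline{\Om^\epsilon}$. Suppose that the maximum of $e$ over $\Si_\delta\times\overline{\Si'}$ is at least $c$ along a sequence $\delta\to0$. By upper semicontinuity, the maximizing pairs eventually lie over $\Om^\epsilon$, so they consist of interior points. The proof of Lemma \ref{comparison} uses the null energy condition only along the null geodesic $\beta$. Here $\beta$ is a straight segment between two points of $\{y>0\}$, so it lies in $\mathbb A$, and we reach a contradiction.

Hence $e<c$ on $\Si_\delta\times\overline{\Si'}$ for small $\delta$. Let $\delta$, $\epsilon$ and $c$ tend to zero in this order, and use the isometry $z\mapsto-z$. We obtain \eqref{unique}, so $\Si'$ is mapped into $\Si$. Its image is open and closed in the connected manifold $\Si$, hence equal to $\Si$.
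\end{proof}

\section{Appendix. Calculations for the null normals}

We prove Lemma \ref{identity}. Our convention is $\overline R(X,Y)=[\bn_X,\bn_Y]-\bn_{[X,Y]}$. Let $\xi$ be one of $\xi_\pm$ and $\xi'$ the other, and drop the index from $\sigma,\omega,\kappa,E$. We compute at a point where $\na e_i=0$, and write $\equiv$ for equality modulo multiples of $\xi$. From $\bn_{e_i}\xi=\sigma_{ij}e_j+\omega_i\xi$ we get
\begin{equation}\label{second}
\bn_{e_k}\bn_{e_i}\xi\equiv(\na_k\sigma_{ij}+\omega_i\sigma_{kj})e_j+\sigma_{ij}A_{kj}.
\end{equation}
Put $\mathcal R=\overline R(\xi,e_k)e_k$. Antisymmetrizing \eqref{second} in $k,i$, pairing with $e_k$ and using $\tr\sigma=0$, we obtain the Codazzi equation
$$\na_k\sigma_{ik}=\sigma_{ik}\omega_k+\lan\mathcal R,e_i\ran.$$
The normal directions do not contribute to $\Ric(\xi,\xi)$, so $\lan\mathcal R,\xi\ran=\Ric(\xi,\xi)$. By \eqref{perp},
$$\sigma_{ij}A_{ij}\equiv\Lambda^{-1}|\sigma|^2\xi',\qquad\mathcal R^\top\equiv\mathcal R+\Lambda^{-1}\Ric(\xi,\xi)\,\xi'.$$
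The trace of \eqref{second} therefore reads
$$\Delta\xi=2\omega_i\bn_{e_i}\xi+\mathcal R+\kappa\xi'+\tilde\kappa\xi$$
for some function $\tilde\kappa$. For $v=\lan V,\xi\ran$ and $v'=\lan V,\xi'\ran$, the product rule and $\lan\mathcal R,V\ran=\lan\overline R(V,e_i)e_i,\xi\ran$ give
\begin{equation}\label{final}
\Delta v-2\omega\cdot\na v=\tilde\kappa v+\kappa v'+E(V).
\end{equation}

Let $V$ be a Killing field. Since $H=0$, we have $\Delta V=\bn^2_{e_i,e_i}V=-\overline R(V,e_i)e_i$. Also $\lan\bn_{e_i}V,e_j\ran$ is skew-symmetric. So $E(V)=0$. Taking $V=Z$ in \eqref{final}, where $v=-v'=\pm1$, we find $\tilde\kappa=\kappa$.

Finally, let $V$ be normal. Then $(\Delta V)^\perp=\Delta^\perp V-\lan V,A_{ij}\ran A_{ij}$ and $\sigma_{ij}\lan\bn_{e_i}V,e_j\ran=\lan A_{ij},\xi\ran\lan A_{ij},V\ran$. Hence $E(V)=\lan\mathcal JV,\xi\ran$. \qed

\end{document}
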